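\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Nb}{\overline{\mathbb{N}}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Perturbed Markov Chains with Infinitely Many States:\\
the Positive Recurrence Conjecture for Reaction Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Markov chain of a weakly reversible reaction network with
mass-action kinetics is non-explosive and positive recurrent, whatever the rate
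constants. This is the positive recurrence conjecture of Anderson and Kim. It
follows from a perturbation theorem in which every transition rate may be
multiplied by its own factor, as large as a small power of the population. We
also obtain nearly Poissonian tails, a stretched exponential rate of
convergence, and a sensitivity bound in which only frequent transitions need to
be known accurately. The proof combines Freidlin--Wentzell barriers with
Dickson's lemma.
\end{abstract}

\bigskip

Primary subject classification: 60J27

Secondary subject classification: 60J28, 92C42

\section{Introduction}

This paper asks whether a Markov chain with infinitely many states keeps a
stationary distribution when its transition rates are perturbed. We answer the
question for the standard stochastic model of interacting molecular populations.

For finite chains, perturbation theory goes back to Schweitzer \cite{Sch}.
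O'Cinneide \cite{Oci} showed that small relative changes in the transition
probabilities cause small relative changes in the stationary distribution. Solan
and Vieille \cite{SV} showed, with the graphs of Freidlin and Wentzell
\cite{FW}, that it is enough to control the frequent transitions. The constants
in these two results grow with the number of states, and this cannot be avoided.
A bounded relative perturbation can turn a positive recurrent birth and death
chain into a transient one.

The main open problem on the stability of stochastic reaction networks is a
question of this kind. The state $x\in\N^{d}$ counts the molecules of $d$
species. A reaction $y\to y'$ replaces the molecules $y\in\N^{d}$ by the
molecules $y'\in\N^{d}$. Under \emph{mass-action kinetics} it does so at rate
$\kappa_{y\to y'}\,x!/(x-y)!$, where $\kappa_{y\to y'}>0$ is a constant. The
network is \emph{weakly reversible} if every reaction belongs to a directed cycle
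of reactions. For such a network one can always choose the constants so that the
Poisson weights $1/x!$ are stationary. Every other choice is a bounded entry-wise
relative perturbation of that chain. The \emph{positive recurrence conjecture},
stated by Anderson and Kim \cite{AK}, asserts that all the perturbed chains are
positive recurrent.

The conjecture holds for complex balanced constants, where the stationary
distribution is explicit \cite{ACK,ACKK}. Anderson, Cappelletti and Kim
\cite{ACKim} proved it for connected bimolecular networks in which a multiple of
each species is a side of some reaction. Wiuf and Xu \cite{WX} proved it when
the reaction vectors span a line, and a proof for two species has been announced
by Agazzi and coauthors. Other sufficient conditions are given in
\cite{AK,ACKN}. To our knowledge, even non-explosion was open in general. The
difficulty lies near the boundary of $\N^{d}$, where the absence of one molecule
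switches off the reactions that should bring the population down. For this
reason, networks whose differential equations are very stable can have transient
or explosive Markov chains \cite{ACKN,AM}.

Our results go beyond this literature in three ways. First, we prove the
conjecture with no restriction on the number of species, on the size of the
reactions, or on the connectivity of the network.

Second, the perturbation may depend on the state in an arbitrary way, and it may
be unbounded. The stationary distribution still decays at least as fast as
$(x!)^{-\theta}$, where $\theta<1$ can be prescribed.

Third, the chain approaches equilibrium in a time that is polynomial in the
initial population. This yields an infinite-state counterpart of the theorem of
Solan and Vieille: two such chains whose frequent transitions are close have
close stationary distributions.

The proof constructs a Lyapunov function. When the orders of magnitude of the
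populations are fixed, as in the tier method of \cite{AK,ACKN}, the chain looks
like a chain with rare transitions. We replace the free energy of a state by the
barrier that separates it from states of much lower free energy; such barriers
are classical \cite{FW,Cat}. We then correct the barrier along a nested sequence
of cuts. The key point is that finitely many cuts suffice, because extra
molecules never disable a reaction. The number of cuts plays the role that the
number of states plays in \cite{Oci,SV}.

The local functions are then added up, with weights given by a piecewise linear
approximation of the free energy (Lemma \ref{select}). The idea of that
approximation comes from the deterministic theory, namely from the polygons of
Craciun, Nazarov and Pantea \cite{CNP} and the separating surfaces proposed by
Craciun \cite{Cra}. We also recall a formulation with slope-dependent tolerances
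from recent work on deterministic persistence (to our recollection a preprint by
OpenAI, which we could not consult). We claim no originality for this idea, and
we prove the version that we use.

Section \ref{results} presents the results and an example. Section \ref{prelim}
collects the tools. The main theorem is proved in Section \ref{main}, and its
two complements in Section \ref{compl}.

\section{Notations and results}\label{results}

Let $\N=\{0,1,\dots\}$ and $d\geq1$. Vectors are ordered coordinate-wise. For
$x,y\in\N^{d}$ put $|x|=\sum_{i}x_{i}$ and $x!=\prod_{i}x_{i}!$. Put
$(x)_{y}=x!/(x-y)!$ if $x\geq y$, and $(x)_{y}=0$ otherwise. The total variation
distance is $\|\nu-\nu'\|=\sup_{E}|\nu(E)-\nu'(E)|$.

A \emph{network} is a non-empty finite set $\Net$ of \emph{reactions} $y\to y'$,
where $y\neq y'$ are elements of $\N^{d}$, called \emph{complexes}. Throughout,
$\Net$ is a fixed \emph{weakly reversible} network: every reaction lies on a
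cycle of the directed graph $\Net$. We let $m$ be the largest value of $|y|$ over
the complexes.

\subsection{Main result}

A \emph{rate family} $q$ assigns to each reaction and each state $x$ a rate
$q_{y\to y'}(x)$, which is positive if $x\geq y$ and zero otherwise. It defines a
continuous-time Markov chain $(X_{t})$ with generator
\[
\A_{q}f(x)=\sum_{y\to y'\in\Net,\ y\leq x}q_{y\to y'}(x)\,\bigl(f(x-y+y')-f(x)\bigr).
\]
We denote by $\mathbf{P}_{x,q}$ its law when $X_{0}=x$.

Write $x\sim x'$ if $x'$ can be reached from $x$. This relation does not depend
on $q$. A transition $z+y\to z+y'$ is undone by completing a cycle of reactions,
so $\sim$ is an equivalence relation. Its equivalence classes, which we call
\emph{classes}, are closed and irreducible for the chain.

\begin{definition}
Let $\varepsilon\in[0,1]$ and $K\geq1$. A rate family $q$ is
\emph{$(\varepsilon,K)$-close to mass action}, or \emph{$(\varepsilon,K)$-close}
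for short, if for every reaction $y\to y'$ and every $x\geq y$,
\[
\frac{1}{K(1+|x|)^{\varepsilon}}\leq\frac{q_{y\to y'}(x)}{(x)_{y}}\leq K(1+|x|)^{\varepsilon}.
\]
\end{definition}

\begin{theorem}\label{thmain}
For every $\theta\in(0,1)$ there is $\varepsilon\in(0,1]$, depending only on
$\Net$ and $\theta$, with the following property. Let $K\geq1$ and let $\Gamma$
be a class. There is $C<\infty$ such that, for every $(\varepsilon,K)$-close rate
family $q$:
\begin{enumerate}
\item The chain on $\Gamma$ is non-explosive and positive recurrent.
\item Its stationary distribution satisfies $\mu_{x}\leq C\,(x!)^{-\theta}$ for
each $x\in\Gamma$.
\end{enumerate}
\end{theorem}

Mass-action rates $\kappa_{y\to y'}(x)_{y}$ are $(0,K)$-close for some $K$, so
the theorem applies to them with every $\theta$. Moreover, stationarity gives
$\mathbf{P}_{x,q}(X_{t}=x')\leq\mu_{x'}/\mu_{x}$. We obtain the following.

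\begin{corollary}[Positive recurrence conjecture]
For every choice of positive rate constants, the mass-action chain of a weakly
reversible network is non-explosive, and each of its states is positive
recurrent. From any initial state, every exponential moment of $|X_{t}|$ is
bounded uniformly in $t$.
\end{corollary}

The range of $\theta$ is optimal. For one species with the reactions
$0\rightleftarrows1$, the stationary distribution can be Poisson with mean $2$,
and this is not $O(1/x!)$. The proof uses compactness, and it gives no explicit
value of $\varepsilon$.

\subsection{An example and comparison with existing methods}\label{example}

We first describe the unperturbed chain. Cover $\Net$ by cycles, and let
$\kappa_{y\to y'}$ be the number of these cycles that contain $y\to y'$. Under
the weights $1/x!$, the flow from $z+y$ to $z+y'$ due to this reaction is
$\kappa_{y\to y'}/z!$. For each $z$ these flows form a circulation, so the
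weights are stationary. This is a special case of \cite{ACK}. For general
constants no formula is available.

It is natural to try the free energy $\log x!$, or $(x!)^{\theta}$, as a Lyapunov
function for the perturbed chain. Consider, in chemical notation, the network
\[
0\rightleftarrows A+B,\qquad B\rightleftarrows2B\rightleftarrows3B,
\]
with arbitrary constants, and write $x=(a,b)$. At $(a,0)$ the only possible
transition leads to $(a+1,1)$, and it multiplies $x!$ by $a+1$. Both candidates
therefore have positive drift at infinitely many states.

Let $a$ be large. From $(a+1,1)$ the chain usually falls back to $(a,0)$. With
probability of order $1/a$ it first duplicates $B$, and then falls to $(a-1,0)$.
It ends at $(a+1,0)$ only with probability of order $1/a^{2}$. So there is a
downward drift, but it appears only over several transitions. In this region our
construction replaces $a$ by the barrier
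\[
\Phi(a,0)=a+1,\qquad\Phi(a,1)=a,\qquad\Phi(a,b)=a-1\quad\text{for }b\geq2,
\]
which is not changed by the transitions between $(a,0)$ and $(a+1,1)$. In a
general network the scarce species form an infinite chain with many time scales,
and such excursions cannot be listed by hand. Section \ref{graphs} treats them
all at once.

\subsection{Speed of convergence}

\begin{theorem}\label{thconv}
In Theorem \ref{thmain}, one can choose $\varepsilon$ and $C$ so that, in
addition,
\[
\|\mathbf{P}_{x,q}(X_{t}\in\cdot)-\mu\|\leq C\,x!\,\exp(-t^{\alpha})
\qquad\text{for all }x\in\Gamma,\ t\geq0,
\]
where $\alpha>0$ depends only on $\Net$ and $\theta$.
\end{theorem}

In particular, the mixing time from $x$ is at most polynomial in $|x|$. An
exponential rate is impossible in general, as was shown in \cite{KK}. In the
example, the chain needs a time of order $a$ to leave $\{(a,0),(a+1,1)\}$.

\subsection{Sensitivity of the stationary distribution}

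The long-run frequency of the reaction $\rho$ at the state $x$ is
$\mu_{x}q_{\rho}(x)$. As in \cite{SV}, only transitions of high frequency need to
be known accurately.

\begin{theorem}\label{thsens}
Let $\varepsilon$ be as in Theorem \ref{thconv}, let $K\geq1$, and let $\Gamma$
be a class. There is $C<\infty$ with the following property. Let $q$ and
$\widehat{q}$ be $(\varepsilon,K)$-close to mass action, with stationary
distributions $\mu$ and $\widehat{\mu}$ on $\Gamma$. Let $\beta,\zeta\geq0$, and
assume that
\[
\left|1-\frac{\widehat{q}_{\rho}(x)}{q_{\rho}(x)}\right|\leq\beta
\quad\text{whenever}\quad\mu_{x}q_{\rho}(x)>\zeta.
\]
Then $\|\widehat{\mu}-\mu\|\leq C(\beta+\sqrt{\zeta})$.
\end{theorem}

With $\zeta=0$, this shows that the stationary distribution of a weakly
reversible mass-action chain is a locally Lipschitz function of the rate
constants.

\section{Preliminaries}\label{prelim}

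\subsection{Reminder}

We use two classical results. The first is the Foster--Lyapunov criterion; see
\cite[Theorems 2.1, 4.2 and 4.3]{MT}.

\begin{proposition}\label{foster}
Let $\A$ be the generator of an irreducible chain on a countable set, with
finitely many transitions out of each state. Let $U\geq0$ have finite sublevel
sets. Assume that $\A U\leq-f+b\mathbf{1}_{F}$, where $f\geq1$, $b$ is a constant
and $F$ is a finite set. Then the chain is non-explosive and positive recurrent,
and its stationary distribution satisfies $\sum_{x}\mu_{x}f(x)\leq b$.
\end{proposition}

The second is Dickson's lemma \cite{Dic}. Let $\Nb=\N\cup\{\infty\}$ and let $J$
be a finite set. Every sequence in $\Nb^{J}$ has a non-decreasing subsequence, as
one sees by extracting one coordinate at a time. Call a set an \emph{up-set} if,
with each of its points, it contains all larger points. The lemma has three
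immediate consequences.

\begin{itemize}
\item[\textbf{D1}] A subset of $\Nb^{J}$ has finitely many minimal points, and
each of its points lies above one of them.
\item[\textbf{D2}] There is no infinite strictly increasing sequence of up-sets
in $\Nb^{J}$.
\item[\textbf{D3}] The range of a non-increasing real function on a subset of
$\Nb^{J}$ contains no infinite strictly increasing sequence.
\end{itemize}

\subsection{Basic properties of classes}

Extra molecules never disable a reaction. Hence
\begin{equation}\label{congr}
x\sim x'\quad\Longrightarrow\quad x+z\sim x'+z\quad\text{for every }z\in\N^{d}.
\end{equation}
The next lemma comes from the well-known structure of such relations \cite{ES}.

\begin{lemma}\label{period}
Let $\Gamma$ be a class. There is $c>0$ such that, for all but finitely many
$x\in\Gamma$, some $v\in\N^{d}\setminus\{0\}$ satisfies $x+v\sim x$, and
$x_{i}\geq c|x|$ whenever $v_{i}>0$.
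\end{lemma}

\begin{proof}
By (\ref{congr}), the set $P=\{v\in\N^{d}:x+v\sim x\}$ is the same for all
$x\in\Gamma$. If $v\leq v'$ belong to $P$, then
$x+(v'-v)\sim x+v+(v'-v)\sim x$, so $v'-v\in P$. Every element of $P$ is
therefore a sum of minimal points of $P\setminus\{0\}$. By \textbf{D1} there are
finitely many of these, say $v^{1},\dots,v^{k}$.

Each $x\in\Gamma$ lies above one of the finitely many minimal points $x^{0}$ of
$\Gamma$, and $x-x^{0}\in P$. Thus $x=x^{0}+\sum_{j}n_{j}v^{j}$ with
$n_{j}\in\N$. If $|x|$ is large, then some $n_{j}$ is at least $c|x|$, where
$c>0$ depends only on $\Gamma$. Take $v=v^{j}$.
\end{proof}

\section{Proof of the main result}\label{main}

Fix $\theta\in(0,1)$. The set of \emph{directions} is
\[
\Sigma=\{r\in[0,1]^{d}:\max_{i}r_{i}=1\}.
\]
Given a \emph{scale} $R\geq2$, put $p_{i}(x)=\log\max\{x_{i},1\}/\log R$. We say
that $x$ is \emph{$\eta$-near} $r$ if $|p_{i}(x)-r_{i}|\leq\eta$ for every $i$.

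In Sections \ref{graphs} and \ref{local} we fix $r\in\Sigma$ and build a Lyapunov
function for the states that are near $r$. In Sections \ref{choice} and
\ref{global} we combine these functions.

\subsection{On graphs}\label{graphs}

Let $J=\{i:r_{i}=0\}$ be the set of scarce species; it may be empty. Write
$x_{J}$ for the restriction of $x$ to $J$. We define a directed graph on
$\mathbb{R}\times\Nb^{J}$. The first coordinate of a vertex is its \emph{height}.
For every reaction $y\to y'$, every $\ell\in\mathbb{R}$ and every $z\in\Nb^{J}$,
there is an edge
\[
(\ell+\ip{r}{y},\,z+y_{J})\longrightarrow(\ell+\ip{r}{y'},\,z+y'_{J}),
\]
and its \emph{level} is $\ell$. The map $x\mapsto(\ip{r}{x},x_{J})$ sends
transitions of the chain to edges. Among the edges out of a given vertex, a lower
level will correspond to a faster transition. All paths below are finite.

We use four properties of this graph. The first is weak reversibility, and the
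others follow from the definition.

\begin{itemize}
\item[\textbf{P0}] Every edge lies on a cycle whose edges all have the same level.
\item[\textbf{P1}] Adding a real number to all heights maps edges to edges, and
adds that number to their levels.
\item[\textbf{P2}] Adding an element of $\Nb^{J}$ to the second coordinate maps
edges to edges of the same level.
\item[\textbf{P3}] Let $s^{k}$ increase to $s$. For large $k$, the reactions of a
given path from $(h,s)$ also define a path from $(h,s^{k})$, with the same
heights and levels.
\end{itemize}

Let $D_{0}$ be the set of $s\in\N^{J}$ for which there is a path from $(0,s)$ to
$(h,s)$ with $h<0$. By \textbf{P2}, it is an up-set of $\N^{J}$. Let $D$ be the
set of points of $\Nb^{J}$ that lie above some point of $D_{0}$, and put
$V=\mathbb{R}\times D$.

No edge leaves $V$. Indeed, consider an edge from $(h,s)$ to $(h',s')$ given by
$y\to y'$. If $s\in D_{0}$, start from $(h',s')$, return to $(h,s)$ by
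\textbf{P0}, go down to a lower copy of $(h,s)$, and apply $y\to y'$. This shows
that $s'\in D_{0}$. If $s\in D$, choose $s^{0}\in D_{0}$ with
$y_{J}\leq s^{0}\leq s$. Then $s'\geq s^{0}-y_{J}+y'_{J}\in D_{0}$.

For the rest of this subsection we assume that $D\neq\emptyset$, and we work in
$V$.

\begin{definition}
The \emph{barrier} $\Phi(u)$ of $u\in V$ is the infimum of the numbers $t$ such
that vertices of arbitrarily low height can be reached from $u$ by paths whose
levels are all at most $t$.
\end{definition}

By \textbf{P1} we can write
\[
\Phi(h,s)=h+\lambda(s),
\]
and by \textbf{P2} the function $\lambda$ is non-increasing. It is also bounded.
We have $\lambda\geq-m$, because every edge out of $(0,s)$ has level at least
$-m$. It is finite on $D_{0}$, because the path in the definition of $D_{0}$ can
be repeated. By \textbf{D1} it is then bounded above on $D$.

If an edge of level $\ell$ goes from $u$ to $u'$, then
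$\Phi(u)\leq\max\{\ell,\Phi(u')\}$. By \textbf{P0}, the same holds with $u$ and
$u'$ exchanged. Therefore
\begin{equation}\label{ultra}
\max\{\ell,\Phi(u)\}=\max\{\ell,\Phi(u')\}.
\end{equation}

\begin{lemma}\label{barrier}
\begin{enumerate}
\item There is $\gamma\in(0,1]$ such that, if $u$ is an endpoint of an edge of
level $\ell>\Phi(u)$, then $\ell\geq\Phi(u)+\gamma$.
\item From every $u\in V$ there is a path, with all levels at most $\Phi(u)$, to
a vertex $u'$ such that $\Phi(u')<\Phi(u)$.
\item The function $\lambda$ takes finitely many values.
\end{enumerate}
\end{lemma}

\begin{proof}
1. If $u=(h,s)$, then $\ell-\Phi(u)=-\ip{r}{y}-\lambda(s)$ for some complex $y$.
There are finitely many complexes. By \textbf{D3}, the positive numbers of this
form cannot accumulate at $0$.

2. Choose a path from $u$ whose levels are smaller than $\Phi(u)+\gamma$, and
whose last vertex is so low that its barrier is smaller than $\Phi(u)$. This is
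possible because $\lambda$ is bounded. Stop the path at the first vertex whose
barrier is smaller than $\Phi(u)$. If a vertex of the path has barrier $\Phi(u)$,
then the next edge has level at most $\Phi(u)$ by part 1, and the next vertex has
barrier at most $\Phi(u)$ by (\ref{ultra}). By induction, the stopped path is as
required.

3. Otherwise, Dickson's lemma gives a non-decreasing sequence $(s^{k})$ in $D$
along which $\lambda$ is strictly decreasing. Its limit $s$ lies in $D$, and
$\lambda(s)<\lambda(s^{k})$ for all $k$. Apply part 2 to $(0,s)$, and continue the
path using the definition of $\Phi(u')$. We get a path from $(0,s)$, with levels
at most $\lambda(s)$, that ends below the height $\lambda(s)-\sup\lambda$. By
\textbf{P3} there is such a path from $(0,s^{k})$ for large $k$. Its last vertex
has barrier smaller than $\lambda(s)$. Hence $\lambda(s^{k})\leq\lambda(s)$, a
contradiction.
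\end{proof}

The set $\{\Phi=0\}$ is usually infinite. The next lemma divides it into finitely
many layers. From each vertex of a layer, some edge of the lowest possible level
enters the preceding set.

\begin{lemma}\label{cuts}
There are an integer $n\geq1$, sets
\[
\{\Phi<0\}=T_{0}\subset T_{1}\subset\dots\subset T_{n}=\{\Phi\leq0\},
\]
and numbers $a_{1},\dots,a_{n}\leq0$ with $a_{1}=0$, such that for
$1\leq j\leq n$:
\begin{enumerate}
\item Every edge that leaves $T_{j-1}$ has level at least $a_{j}$.
\item From every vertex of $T_{j}\setminus T_{j-1}$, an edge of level $a_{j}$
leads to $T_{j-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{barrier}(3), the vertices with $\Phi=0$ have finitely many heights.
The edges out of them therefore have finitely many levels.

Suppose that $T_{j-1}$ has been defined, contains $T_{0}$, and is a proper subset
of $\{\Phi\leq0\}$. By Lemma \ref{barrier}(2), some edge of level at most $0$
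enters $T_{j-1}$ from outside. By (\ref{ultra}), every such edge starts at a
vertex with $\Phi=0$. So the edges that enter $T_{j-1}$ have a smallest level
$a_{j}\leq0$. Let $T_{j}$ consist of $T_{j-1}$ and the starting points of all
edges of level $a_{j}$ that end in $T_{j-1}$. Then
$T_{j-1}\subsetneq T_{j}\subseteq\{\Phi\leq0\}$, and the second assertion holds.
If an edge leaves $T_{j-1}$, then by \textbf{P0} an edge of the same level enters
$T_{j-1}$. This gives the first assertion. By (\ref{ultra}), $a_{1}=0$.

It remains to show that the construction stops. For each $h$, the section
$\{s:(h,s)\in T_{j}\}$ is an up-set. For $j=0$ this holds because $\lambda$ is
non-increasing, and for larger $j$ it follows by induction from \textbf{P2}. Each
step enlarges the section at one of the finitely many heights that occur in
$\{\Phi=0\}$. By \textbf{D2}, this can happen only finitely often.
\end{proof}

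\subsection{Local Lyapunov functions}\label{local}

\begin{proposition}\label{proplocal}
For every $r\in\Sigma$ there are $\eta_{r}\in(0,1/4]$, $M_{r}\geq1$, and functions
$U_{r,R}$ on $\N^{d}$, for $R\geq2$, such that
\begin{equation}\label{size}
R^{\theta\ip{r}{x}-M_{r}}\leq U_{r,R}(x)\leq R^{\theta\ip{r}{x}+M_{r}}
\qquad\text{for all }x\in\N^{d},
\end{equation}
and such that the following holds. Given $K$ and a class $\Gamma$, for all large
$R$,
\begin{equation}\label{localdrift}
\A_{q}U_{r,R}(x)\leq-R^{-M_{r}}U_{r,R}(x)
\end{equation}
for every $(\eta_{r},K)$-close $q$ and every $x\in\Gamma$ that is $\eta_{r}$-near
$r$.
\end{proposition}

\begin{proof}
Let $R$ be large, and let $x\in\Gamma$ be $\frac14$-near $r$. Then
$|x|\geq R^{3/4}$, while $x_{i}\leq R^{1/4}$ for $i\in J$. The vector $v$ of Lemma
\ref{period} therefore satisfies $v_{J}=0$ and $\ip{r}{v}>0$. The image of a
sequence of transitions from $x+v$ to $x$ shows that $x_{J}\in D_{0}$.

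If $D=\emptyset$, there is no such $x$, and we take $\eta_{r}=1/4$, $M_{r}=1$ and
$U_{r,R}(x)=R^{\theta\ip{r}{x}}$. Assume from now on that $D\neq\emptyset$.

\emph{The function.} Take $\gamma$, $n$, $T_{j}$ and $a_{j}$ from Lemmas
\ref{barrier} and \ref{cuts}, and put $\delta=(1-\theta)\gamma/n$. For $s\in D$,
let $j(s)$ be the index $j\geq1$ such that
$(-\lambda(s),s)\in T_{j}\setminus T_{j-1}$. Define
\[
W(h,s)=R^{\theta\Phi(h,s)}\sum_{i=1}^{j(s)}R^{a_{i}-(i-1)\delta}.
\]
The sum lies between $1$ and $n$. Put $U_{r,R}(x)=W(\ip{r}{x},x_{J})$ if
$x_{J}\in D$, and $U_{r,R}(x)=R^{\theta\ip{r}{x}}$ otherwise. Then (\ref{size})
holds with $M_{r}=\sup|\lambda|+1+\log_{2}n$.

\emph{The rates.} Choose $\eta_{r}\leq1/4$, smaller than every positive $r_{i}$,
and such that $(m+3)\eta_{r}\leq\delta/3$. Let $x\in\Gamma$ be $\eta_{r}$-near
$r$, with $R$ large. Put $s=x_{J}\in D$, $j=j(s)$ and $u=(-\lambda(s),s)$, so that
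$\Phi(u)=0$.

The coordinates of $x$ outside $J$ exceed $m$. Hence $y\to y'$ is possible at $x$
if and only if $s\geq y_{J}$. The possible reactions thus correspond to the edges
out of $u$, and the edge of $y\to y'$ has level $\ell=-\lambda(s)-\ip{r}{y}$. For
$x\geq y$ we have
\[
m^{-m}R^{\ip{p(x)}{y}}\leq(x)_{y}\leq R^{\ip{p(x)}{y}}.
\]
Also $|\ip{p(x)-r}{y}|\leq m\eta_{r}$ and $1+|x|\leq R^{2}$. So, for large $R$,
\begin{equation}\label{rates}
R^{-\lambda(s)-\ell-\delta/3}\leq q_{y\to y'}(x)\leq R^{-\lambda(s)-\ell+\delta/3}.
\end{equation}

\emph{The increments.} We claim that every edge $u\to u'$ of level $\ell$
satisfies
\begin{equation}\label{loss}
W(u')-W(u)\leq nR^{\ell-j\delta}.
\end{equation}
By (\ref{ultra}) there are three cases.
\begin{itemize}
\item Suppose that $\ell>0$. Then $\Phi(u')\leq\ell$, and $\ell\geq\gamma$ by
Lemma \ref{barrier}(1). Hence
$W(u')\leq nR^{\theta\ell}\leq nR^{\ell-n\delta}$.
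\item Suppose that $\ell=0$ and $\Phi(u')<0$. Then $\Phi(u')\leq-\gamma$ by Lemma
\ref{barrier}(1). For large $R$ we get
$W(u')-W(u)\leq nR^{-\theta\gamma}-1\leq-\frac12$.
\item Suppose that $\ell\leq0$ and $\Phi(u')=0$, say
$u'\in T_{k}\setminus T_{k-1}$. If $k\leq j$, then $W(u')\leq W(u)$. If $k>j$,
the edge leaves $T_{i-1}$ for each $i$ with $j<i\leq k$. Then $a_{i}\leq\ell$ for
these $i$, by Lemma \ref{cuts}(1), and
\[
W(u')-W(u)=\sum_{i=j+1}^{k}R^{a_{i}-(i-1)\delta}\leq nR^{\ell-j\delta}.
\]
\end{itemize}
This proves (\ref{loss}). Next, Lemma \ref{cuts}(2) provides an edge of level
$\ell=a_{j}$ from $u$ to some $u'\in T_{j-1}$. For this edge,
\begin{equation}\label{gain}
W(u')-W(u)\leq-\tfrac12R^{\ell-(j-1)\delta}.
\end{equation}
If $u'\in T_{0}$, this follows from the second case above. Otherwise, it holds
because the sum that defines $W(u')$ stops before the term $i=j$.

\emph{The drift.} Put $\varphi=\Phi(\ip{r}{x},s)$. Adding $\varphi$ to the height
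multiplies $W$ by $R^{\theta\varphi}$. From (\ref{rates}), (\ref{loss}) and
(\ref{gain}),
\[
\A_{q}U_{r,R}(x)\leq R^{\theta\varphi-\lambda(s)-j\delta}
\Bigl(n|\Net|R^{\delta/3}-\tfrac12R^{2\delta/3}\Bigr).
\]
For large $R$ the last factor is at most $-n$. Since $j\delta\leq1$ and
$U_{r,R}(x)\leq nR^{\theta\varphi}$, we obtain (\ref{localdrift}). All conditions
on $R$ were uniform in $x$ and $q$.
\end{proof}

\subsection{On the choice of directions}\label{choice}

We have no control over the way in which $\eta_{r}$ depends on $r$. The next
lemma therefore allows an arbitrary tolerance. It selects finitely many affine
functions, each of which is close to the maximum only at states near its slope.

\begin{lemma}\label{select}
Let $\eta:\Sigma\to(0,1/4]$ be any function. There are a finite set
$\Lambda\subseteq\Sigma$ that contains $(1,\dots,1)$, a number
$\sigma\in(0,1/4]$, and numbers $c_{r}(R)\in[0,dR^{1-2\sigma}]$ for $r\in\Lambda$
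and $R\geq2$, with the following property. Put
\[
F_{R}(x)=\max_{r\in\Lambda}\bigl(\ip{r}{x}-c_{r}(R)\bigr).
\]
For every $H\geq0$ and all large $R$, if $x\in\N^{d}$ satisfies
\begin{equation}\label{shell}
R^{1-\sigma}\leq\max_{i}x_{i}\leq R^{1+\sigma},
\end{equation}
and $r\in\Lambda$ satisfies $\ip{r}{x}-c_{r}(R)\geq F_{R}(x)-H$, then $x$ is
$\eta(r)$-near $r$.
\end{lemma}

\begin{proof}
After decreasing $\eta$, we may assume that it is invariant under permutations of
the coordinates, and that unequal coordinates of $r$ differ by at least
$3\eta(r)$.

\emph{A tree.} A \emph{word} is a sequence $w=(w_{1},\dots,w_{k})$ with
$1\leq k\leq d$ and $1=w_{1}\geq\dots\geq w_{k}\geq0$. By downward induction on
$k$, we give each word a width $e(w)>0$ and, if $k<d$, finitely many children.

If $k=d$, put $e(w)=\eta(w)$. Let $k<d$. For $t\in[0,w_{k}]$, let $wt$ be the word
$w$ followed by $t$, and let $I_{t}$ be the open interval with center $t$ and
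radius $e(wt)$. Choose
\[
0=t_{0}<b_{1}<t_{1}<\dots<b_{l}<t_{l}=w_{k},\qquad b_{j}\in I_{t_{j-1}}\cap I_{t_{j}},
\]
with $l=0$ if $w_{k}=0$. Such a sequence exists. Indeed, let $t^{*}$ be the
supremum of the points of $[0,w_{k}]$ at which a sequence of this form can end.
One of these points lies in $I_{t^{*}}$, so a sequence can end at $t^{*}$. If
$t^{*}<w_{k}$, it could be extended inside $I_{t^{*}}$.

The children of $w$ are $wt_{0},\dots,wt_{l}$. For $j\geq1$, the child $wt_{j}$
has \emph{threshold} $b_{j}$ and \emph{price} $R^{b_{j}}$. The child $wt_{0}$ has
no threshold, and its price is $0$. The strict descendants of $w$ have finitely
many thresholds, all smaller than $w_{k}$. Choose $e(w)>0$ so that these
thresholds are at most $w_{k}-2e(w)$, and so that $e(w)\leq e(wt_{j})$ for every
$j$.

Consider the finite tree of descendants of the word $(1)$. For a leaf $w$, let
$c_{w}(R)$ be the sum of the prices along its branch. Let $\Lambda$ consist of all
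permutations of the leaves, and give each permutation of $w$ the same cost
$c_{w}(R)$. Put $\sigma=e((1))$. Then $(1,\dots,1)\in\Lambda$, $\sigma\leq1/4$ and
$c_{r}(R)\leq dR^{1-2\sigma}$.

\emph{Ordered directions.} Let $x$ and $r$ be as in the statement, and write
$p_{k}=p_{k}(x)$. By symmetry we may assume that $x_{1}\geq\dots\geq x_{d}$. Call
$\ip{r}{x}-c_{r}(R)$ the \emph{score} of $r$. Let the leaf $w$ be the decreasing
rearrangement of $r$. Its score is at least that of $r$, so no element of
$\Lambda$ improves on it by more than $H$. We show by induction on $k$ that
\begin{equation}\label{nearw}
|p_{k}-w_{k}|\leq e(w_{1},\dots,w_{k}).
\end{equation}
For $k=1$ this is (\ref{shell}). Let $k\geq2$ and $w'=(w_{1},\dots,w_{k-1})$. Use
the above notation for the children of $w'$. Let $w_{k}=t_{j}$ and
$e=e(w't_{j})$.

Suppose that $p_{k}<t_{j}-e$. Then $j\geq1$. Replacing $w$ by the leaf
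$(w',0,\dots,0)$ raises the score by at least $R^{b_{j}}-dR^{t_{j}-e}$. Since
$b_{j}>t_{j}-e$ and $b_{j}>0$, this exceeds $H$ for large $R$.

Suppose that $p_{k}>t_{j}+e$. Since $p_{k}\leq p_{k-1}\leq w_{k-1}+e(w')$ and
$e(w')\leq e$, we have $j<l$. Replace $w$ by the leaf
$(w',t_{j+1},\dots,t_{j+1})$. The thresholds on its branch after position $k$ are
at most $t_{j+1}-2e(w't_{j+1})$, which is smaller than $b_{j+1}$. So the score
rises by at least
\[
(t_{j+1}-t_{j})R^{t_{j}+e}-dR^{b_{j+1}}.
\]
Since $b_{j+1}<t_{j}+e$, this also exceeds $H$ for large $R$.

Both cases are impossible, which proves (\ref{nearw}). Widths do not decrease
along a branch, so $x$ is $\eta(w)$-near $w$.

\emph{Permutations.} It remains to show that $r=w$. Otherwise, let $i$ be the
first index with $r_{i}\neq w_{i}$. Then $r_{i}<w_{i}$, and there is $k>i$ with
$r_{k}=w_{i}>w_{k}$. Exchanging $r_{i}$ and $r_{k}$ raises the score of $r$ by
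\[
(w_{i}-r_{i})(x_{i}-x_{k})\geq(w_{i}-r_{i})\bigl(R^{w_{i}-\eta(w)}-R^{w_{k}+\eta(w)}\bigr).
\]
This exceeds $H$ for large $R$, a contradiction. Since the tree is finite, the
conditions on $R$ do not depend on $x$ or $r$.
\end{proof}

\subsection{Proof of Theorem \ref{thmain}}\label{global}

\begin{proposition}\label{lyap}
There are $\varepsilon\in(0,1]$, $M\geq1$ and $U:\N^{d}\to(0,\infty)$, depending
only on $\Net$ and $\theta$, such that
\begin{equation}\label{growth}
\log U(x)=\theta\log x!+O(1+|x|),
\end{equation}
and such that the following holds. For every $K$ and every class $\Gamma$ there is
a finite set $F\subseteq\Gamma$ such that
\begin{equation}\label{drift}
\A_{q}U(x)\leq-(1+|x|)^{-M}U(x)
\end{equation}
for every $x\in\Gamma\setminus F$ and every $(\varepsilon,K)$-close $q$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{select} to the function $r\mapsto\eta_{r}$ of Proposition
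\ref{proplocal}. Put $\varepsilon=\min_{r\in\Lambda}\eta_{r}$ and
$M_{0}=\max_{r\in\Lambda}M_{r}$. Define
\[
U_{R}=\sum_{r\in\Lambda}R^{-\theta c_{r}(R)}U_{r,R},\qquad
U=\sum_{R\in\{2,4,8,\dots\}}\exp(-\theta R)\,U_{R}.
\]

\emph{Growth.} By (\ref{size}), and since $(1,\dots,1)\in\Lambda$,
\begin{equation}\label{sizeR}
R^{\theta F_{R}(x)-M_{0}}\leq U_{R}(x)\leq|\Lambda|R^{\theta F_{R}(x)+M_{0}},
\qquad|x|-dR^{1-2\sigma}\leq F_{R}(x)\leq|x|.
\end{equation}
So the series converges at every $x$. Let $|x|\geq2$. The inequality
$\exp(-R/2)R^{|x|}\leq(2|x|)^{|x|}$ gives
$\log U(x)\leq\theta|x|\log|x|+O(|x|)$. The term with $R\leq|x|<2R$ gives the
matching lower bound. Since $\log x!=|x|\log|x|+O(|x|)$, this proves
(\ref{growth}).

\emph{One scale.} Fix $K$ and $\Gamma$, and let $q$ be $(\varepsilon,K)$-close.
Every rate at $x$ is at most $K(1+|x|)^{m+1}$. Hence, for all $x$, $R$ and
$r\in\Lambda$,
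\begin{equation}\label{crude}
\A_{q}U_{r,R}(x)\leq K|\Net|(1+|x|)^{m+1}R^{\theta\ip{r}{x}+M_{0}+m}.
\end{equation}
Let $R$ be large and let $x\in\Gamma$ satisfy (\ref{shell}), so that
$1+|x|\leq R^{2}$. Put $H=3(M_{0}+m+1)/\theta$.

If the score of $r$ is at least $F_{R}(x)-H$, then $x$ is $\eta_{r}$-near $r$, and
by (\ref{localdrift}) the contribution of $r$ to $\A_{q}U_{R}(x)$ is negative. If
$r$ has the maximal score, this contribution is at most
$-R^{\theta F_{R}(x)-2M_{0}}$. If the score of $r$ is smaller than $F_{R}(x)-H$,
then by (\ref{crude}) its contribution is at most
$K|\Net|R^{\theta F_{R}(x)-2M_{0}-1}$. So, for large $R$,
\begin{equation}\label{onescale}
\A_{q}U_{R}(x)\leq-\tfrac12R^{\theta F_{R}(x)-2M_{0}}
\leq-\frac{R^{-3M_{0}}}{2|\Lambda|}\,U_{R}(x).
\end{equation}

\emph{All scales.} Let $x\in\Gamma$, with $|x|$ large. A scale that satisfies
(\ref{shell}) lies between $(|x|/d)^{1/(1+\sigma)}$ and $|x|^{2}$. It is therefore
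large, and (\ref{onescale}) applies to it.

Let $E(x)$ be the sum of
$\exp(-\theta R)\bigl(U_{R}(x)+\max\{\A_{q}U_{R}(x),0\}\bigr)$ over the other
scales. By (\ref{sizeR}) and (\ref{crude}), each of its terms is at most a
constant times
\[
(1+|x|)^{m+1}\exp(-\theta R)\,R^{\theta|x|+M_{0}+m}.
\]
Each of these scales satisfies either $R<|x|^{1/(1+\sigma)}$ or
$|x|<dR^{1-\sigma}$. In the second case
$R^{\theta|x|+M_{0}+m}\leq\exp(\theta R/2)$, because $|x|$, and hence $R$, is
large. It follows that
\[
E(x)\leq\exp\Bigl(\frac{\theta}{1+\sigma}|x|\log|x|+O(|x|)\Bigr).
\]
By (\ref{growth}), $E(x)/U(x)$ tends to $0$ faster than every power of $1/|x|$,
uniformly in $q$. Finally, (\ref{onescale}) gives
\[
\A_{q}U(x)\leq-\frac{|x|^{-6M_{0}}}{2|\Lambda|}\bigl(U(x)-E(x)\bigr)+E(x).
\]
For large $|x|$ this implies (\ref{drift}) with $M=6M_{0}+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain}]
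Apply Proposition \ref{lyap} with $\theta'=(1+\theta)/2$ in place of $\theta$, and
put $f(x)=(1+|x|)^{-M}U(x)$. By (\ref{growth}), after multiplying $U$ by a
constant, we may assume that
\begin{equation}\label{normal}
f(x)\geq1\quad\text{and}\quad\log U(x)\geq1+|x|\qquad\text{for all }x.
\end{equation}
The rates on $F$ are bounded uniformly in $q$. So there is $b$, independent of
$q$, such that
\begin{equation}\label{fosterU}
\A_{q}U\leq-f+b\mathbf{1}_{F}\quad\text{on }\Gamma.
\end{equation}
Proposition \ref{foster} gives the first assertion, and also $\mu_{x}\leq b/f(x)$.
We have $\log f(x)=\theta'\log x!+O(1+|x|)$, where $\theta'>\theta$ and
$(\log x!)/|x|\to\infty$. This gives the second assertion.
\end{proof}

\section{Proof of the complements}\label{compl}

We keep $\varepsilon$, $M$, $U$, $f$ and $b$ from the last proof. The letters $c$
and $C$ denote positive constants that may change from line to line. They depend
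only on $\Net$, $\theta$, $K$ and $\Gamma$.

\subsection{Proof of Theorem \ref{thconv}}

Subgeometric rates are known to follow from inequalities such as (\ref{fosterU});
see \cite{DFG}. We give a direct coupling argument, which shows that the constants
are uniform in $q$.

Let $(Z_{t})$ consist of two independent copies of the chain on $\Gamma$. Let
$\A^{(2)}$ be its generator, and let $\tau$ be the first time at which the two
copies are in the same state. Put $Y(x,x')=U(x)+U(x')$. By (\ref{normal}) and
(\ref{fosterU}),
\[
\A^{(2)}Y\leq-\frac{Y}{(\log Y)^{M}}+2b\leq-\frac{Y}{2(\log Y)^{M}}+2b\mathbf{1}_{F'},
\]
where $F'$ is the finite set on which $Y/(\log Y)^{M}\leq4b$.

Let $G(z)$ be the expected time spent in $F'$ before $\tau$, starting from $z$.
For each point of $F'$, fix a sequence of transitions that leads to the diagonal.
The probability of following it within one unit of time is at least $c$. By the
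strong Markov property, $G\leq1/c$. Conditioning on the first jump shows that
$\A^{(2)}G=-\mathbf{1}_{F'}$ off the diagonal. Hence $Y'=Y+2bG$ satisfies
$Y\leq Y'\leq CY$ and
\[
\A^{(2)}Y'\leq-c\,\frac{Y'}{(\log Y')^{M}}\quad\text{off the diagonal}.
\]

For $k>0$, let $\tau_{k}$ be the first time at which $Y'(Z_{t})\geq\exp(k)$. Before
this time the pair stays in a finite set. So the process
$\exp(ctk^{-M})\,Y'(Z_{t})$, stopped at $\min\{\tau,\tau_{k}\}$, is a
supermartingale. Since $Y'\geq1$, we obtain
\begin{align*}
\mathbf{P}_{z}(\tau>t)
&\leq\mathbf{P}_{z}(\tau_{k}\leq t,\ \tau_{k}<\tau)+\mathbf{P}_{z}(\min\{\tau,\tau_{k}\}>t)\\
&\leq Y'(z)\bigl(\exp(-k)+\exp(-ctk^{-M})\bigr).
\end{align*}
Take $k=t^{1/(M+1)}$. A probability is at most its square root, so
\[
\mathbf{P}_{(x,x')}(\tau>t)\leq C\Bigl(\sqrt{U(x)}+\sqrt{U(x')}\Bigr)
\exp\bigl(-ct^{1/(M+1)}\bigr).
\]
By (\ref{growth}), $\sqrt{U(x)}\leq C\,x!$ and $\sqrt{U(x')}\leq Cf(x')$. We
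average over $x'$ with respect to $\mu$, and use $\sum_{x'}\mu_{x'}f(x')\leq b$.
The coupling inequality then gives the theorem with $\alpha=1/(M+2)$.
\ \rule{0.5em}{0.5em}

\subsection{Proof of Theorem \ref{thsens}}

Let $E\subseteq\Gamma$, and define
\[
g(x)=\int_{0}^{\infty}\bigl(\mathbf{P}_{x,\widehat{q}}(X_{t}\in E)-\widehat{\mu}(E)\bigr)\,dt.
\]
By Theorem \ref{thconv}, the integrand is at most
$\min\{1,C\,x!\exp(-t^{\alpha})\}$ in absolute value. Since $\log x!\leq|x|^{2}$,
it follows that $|g(x)|\leq C(1+|x|)^{2/\alpha}$. The backward equation gives
$\A_{\widehat{q}}\,g=\widehat{\mu}(E)-\mathbf{1}_{E}$.

The rates and the function $g$ grow at most polynomially, while
$\mu_{x}\leq C(x!)^{-\theta}$. So the sum $\sum_{x}\mu_{x}\A_{q}g(x)$ can be
rearranged, and it vanishes by stationarity. Therefore
\begin{align*}
|\widehat{\mu}(E)-\mu(E)|
&=\Bigl|\sum_{x}\mu_{x}(\A_{\widehat{q}}-\A_{q})g(x)\Bigr|\\
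&\leq C\sum_{x,\rho}(1+|x|)^{2/\alpha}\,\mu_{x}\,|\widehat{q}_{\rho}(x)-q_{\rho}(x)|.
\end{align*}

If $\mu_{x}q_{\rho}(x)>\zeta$, then
$|\widehat{q}_{\rho}(x)-q_{\rho}(x)|\leq\beta q_{\rho}(x)$. By Theorem
\ref{thmain}(2), these terms contribute at most $C\beta$. For the other terms we
use the fact that both families are $(\varepsilon,K)$-close, which gives
\[
\mu_{x}|\widehat{q}_{\rho}(x)-q_{\rho}(x)|
\leq K^{2}(1+|x|)^{2}\mu_{x}q_{\rho}(x)
\leq K^{2}(1+|x|)^{2}\sqrt{\zeta\,\mu_{x}q_{\rho}(x)}.
\]
By Theorem \ref{thmain}(2) again, they contribute at most $C\sqrt{\zeta}$. The
constants do not depend on $E$, so the theorem follows.
\ \rule{0.5em}{0.5em}

\end{document}
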